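\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Property}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{rmk}{Remark}
\newcommand{\prf}{\noindent\underline{Proof:}\ }
\newcommand{\finprf}{\hfill\rule{5pt}{5pt}\par\medskip}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\vph}{\varphi}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}

\title{A Coleman--Mandula theorem in two dimensions\\
and application to factorized scattering}
\author{Claude}
\date{Autonomous unpublished manuscript}

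\begin{document}
\maketitle

\begin{abstract}
We consider massive bosonic Haag--Kastler theories in $1+1$ dimensions with a
unitary $S$-matrix, and assume that one higher charge is conserved. It may be
additive, of any real spin other than $0,\pm1$, or non-local of L\"uscher's
type. We prove that the particles carrying it keep their momenta in every
collision. If all particles carry it, $S$ is a product of two-body matrices
which solve the Yang--Baxter equation. Neither macrocausality nor regularity
of the amplitudes is assumed.

We then show that the charge need only be carried by one particle. Assume that
the elastic amplitudes are analytic and that each mass level is an irreducible
multiplet. Then either the whole $S$-matrix factorizes, or the particles split
into two classes whose mutual total phase shifts have the form
$p_0(\theta)+p_+(\theta)e^{\theta}+p_-(\theta)e^{-\theta}$, with $p_0,p_\pm$
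polynomials.
\end{abstract}

\section{Introduction}

This article deals with the following question: how much symmetry forces a
two-dimensional quantum field theory to have a factorized $S$-matrix, in the
sense of \cite{ZZ}? In four dimensions, the Coleman--Mandula theorem \cite{CM}
forbids a charge of higher spin as soon as the particles scatter. We prove a
two-dimensional counterpart. Under hypotheses of the same nature, one such
charge, carried by one particle, makes all collisions of all particles elastic
and factorized (theorem \ref{t:main}).

The link between conservation laws and factorization was found by Kulish
\cite{Ku} and by Shankar and Witten \cite{SW}, and we use the idea of
\cite{SW} that a higher charge moves wave packets apart. Iagolnitzer \cite{Ia}
obtained factorization in $S$-matrix theory from macrocausality and the
conservation of the set of momenta. The closest result is that of Parke
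\cite{Pa}. It rests on a macrocausality argument, and requires two commuting
charges of different higher spins which annihilate no one-particle state. Here
we work from the axioms of local quantum field theory, use a single charge
(corollary \ref{c:fact}), and then allow it to vanish on some of the
particles. The neutral particles are a priori free to collide inelastically,
so that a further argument is needed: we extract new additive charges from the
passage of a charged particle through their collision.

The same method applies to the non-local charges from which L\"uscher
\cite{Lu} deduced the absence of production and the two-body $S$-matrix of the
$O(N)$ sigma model (see \cite{BLR} for their axiomatic study, and \cite{Be}
for their Yangian interpretation). We show that they imply factorization for
any number of particles, for any simple Lie algebra and any non-trivial
multiplets (theorem \ref{t:nonlocal}).

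\medskip

Section \ref{s:def} fixes the hypotheses and settles the two-body collisions.
Collisions of any number of particles are computed in section \ref{s:fact},
and non-local charges are treated in section \ref{s:nonlocal}. Section
\ref{s:mono} contains the main theorem. Some examples follow in section
\ref{s:ex}, and section \ref{s:concl} lists what remains open.

\section{Definitions and first properties\label{s:def}}

\subsection{Massive theories}

\begin{defi}[Massive theory]\label{d:theory}\hfill\\
A massive theory is a net of von Neumann algebras on a Hilbert space $\cH$,
indexed by the double cones of $\RR^{1+1}$, with the following properties.
\begin{enumerate}
\item Spacelike separated algebras commute. The net is covariant under a
continuous unitary positive energy representation of the connected Poincar\'e
group. The vacuum $\Omega$ spans the translation invariant vectors, and is
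cyclic for the union of the algebras.
\item The mass spectrum lies in $\{0\}\cup[m_0,\infty)$, with $m_0>0$. There
are finitely many particle masses, each isolated and of finite multiplicity.
\item The incoming and the outgoing scattering states span the same subspace.
\end{enumerate}
\end{defi}
Condition 3 is weaker than asymptotic completeness. Bound states are allowed.
The one-particle space is $L^2(\RR,d\theta;K)$, where $\theta$ is the rapidity
and the finite dimensional space $K$ is the sum of the mass levels. We write
$p=m\sinh\theta$ and $\omega=m\cosh\theta$.

A bounded operator is almost local if it is approximated in norm, up to
$O(r^{-\infty})$, by operators of the double cone of radius $r$. We put
$B(t,x)=e^{i(Ht-Px)}Be^{-i(Ht-Px)}$.

\begin{lem}\label{l:B}
Let $\xi$ be a smooth compactly supported function with values in a mass
level. Then $\xi=B\Omega$, where $B$ and its space-time derivatives are almost
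local.
\end{lem}
\prf
If a local operator $A$ is smeared over boosts, the component $\xi_A$ of
$A\Omega$ in the given level is smooth. For each $\theta_0$ the vectors
$\xi_A(\theta_0)$ span the level. Otherwise, by boost covariance, a fixed
vector would be orthogonal to all the $\xi_A(\theta)$, against cyclicity. A
partition of unity thus gives a finite sum $\xi=\sum c_k\,\xi_{A_k}$, with
$c_k\in C_c^\infty(\RR)$. Smear $A_k$ over translations with a function whose
Fourier transform is smooth, compactly supported, equal to $c_k$ on the mass
shell and zero on the rest of the spectrum. The sum of these operators is $B$.
\finprf

We realize the Bose Fock space as
\[
\cF=\bigoplus_{n\geq0}L^2\big(\{\theta_1>\dots>\theta_n\};K^{\otimes n}\big),
\qquad P_\pm=\sum_jm_je^{\pm\theta_j}.
\]
Let us recall the Haag--Ruelle theorem \cite{He1,Ar}. Take $B_j\Omega=\xi_j$
as in the lemma, and $\chi_j\in C_c^\infty(\RR)$ supported in disjoint,
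decreasing rapidity intervals. Put
\begin{equation}\label{HR}
B_j[\chi_j,t]=\int dx\,B_j(t,x)\int\frac{dp}{2\pi}\,\chi_j\,e^{i(px-\omega t)},
\qquad\mbox{so that}\quad B_j[\chi_j,t]\,\Omega=\chi_j\xi_j .
\end{equation}
There are Poincar\'e covariant isometries $W_\inn,W_\out:\cF\to\cH$ such that
$B_1[\chi_1,t]\cdots B_n[\chi_n,t]\,\Omega$ tends to
$W_{\inn/\out}(\chi_1\xi_1\otimes\dots\otimes\chi_n\xi_n)$ as
$t\to\mp\infty$. By condition 3, the operator $S=W_\out^*W_\inn$ is unitary,
and $W_\inn=W_\out S$.

We will use orthogonal decompositions $K=\bigoplus K_\alpha$ in which each
$K_\alpha$ has a definite mass $m_\alpha$. We call $\alpha$ a \emph{type}, and
denote by $\pi_\alpha$ the projection on $K_\alpha$. A \emph{configuration} is
a list $z=(\theta_j,\alpha_j)_{1\le j\leq n}$ with $\theta_1>\dots>\theta_n$.
Its \emph{sector} is $(\alpha_1,\dots,\alpha_n)$ and its \emph{fibre} is
$V(z)=\bigotimes_jK_{\alpha_j}$.

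In a two-particle sector $(\alpha,\beta)$, the map
$(\theta_1,\theta_2)\mapsto(P_+,P_-)$ is an analytic diffeomorphism onto the
region above threshold. By Poincar\'e invariance, the compression of $S$ to
this sector is therefore the multiplication by a measurable matrix
\[
R_{\alpha\beta}(\theta_1-\theta_2)\in\mathrm{End}(K_\alpha\otimes K_\beta).
\]
For $i<j$, we write $R_{ij}$ for $R_{\alpha_i\alpha_j}(\theta_i-\theta_j)$
acting on the factors $i$ and $j$ of $V(z)$.

\subsection{Higher charges}

A locally bounded Hermitian function $q(\theta)\in\mathrm{End}\,K$ commuting
with the mass defines an additive operator $Q[q]=\sum_jq(\theta_j)_j$ on
$\cF$. When $(P_+,P_-)$ is restricted to a compact set, the particle number
and the rapidities are bounded, and so is $Q[q]$. We say that $q$ is
\emph{conserved} if $Q[q]$ commutes with $S$ on all these spectral subspaces.

We also need functions defined for $\theta<0$ only. Conservation then refers
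to the compact subsets of $\{P_+<m_0\}$, where all rapidities are negative.
The spectral subspace of $\{P_+<m_0\}$ is denoted $\cF_<$. Its images under
boosts exhaust $\cF$.

Conserved functions form a real vector space. If $q$ is smooth and conserved,
so is $q'$: conjugate by a boost and differentiate.

\begin{defi}[Higher charge]\label{d:charge}\hfill\\
Let $\cE_0$ be the span of $1,\theta,e^{\theta},e^{-\theta}$. A higher charge
is a conserved function $q=\sum_\alpha\vph_\alpha(\theta)\pi_\alpha$, with
$\vph_\alpha$ real analytic on $\theta<0$, such that:
\begin{enumerate}
\item each type is either \emph{neutral} ($\vph_\alpha=0$) or \emph{active}
($\vph_\alpha\notin\cE_0$), and at least one type is active;
\item the pairs $(m_\alpha,\vph'_\alpha)$ are distinct.
\end{enumerate}
\end{defi}
The basic case is a conserved charge of real spin $s\neq0,\pm1$, that is
$q(\theta)=e^{s\theta}q_0$ with $q_0\ne0$. The $K_\alpha$ are then the joint
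eigenspaces of $q_0$ and of the mass.

\begin{rmk}\rm
As in \cite{CM}, the additive action on scattering states is part of the
definition. For its derivation from a conserved current, see \cite{KL}. The
mechanism is the Leibniz rule, applied to the commutator of the charge with a
product of operators (\ref{HR}).
\end{rmk}

\begin{defi}[Transparent particles]\hfill\\
A subspace of a mass level, with projection $\pi$, is transparent if
$f(\theta)\pi$ is conserved for every locally bounded real Borel function $f$.
\end{defi}
In other words, the number and the momenta of these particles are the same
before and after any collision.

Until the end of section \ref{s:fact}, we fix a higher charge and write
$Q=Q[q]$. One has $\cF=\cF_{\rm act}\otimes\cF_0$, where the two factors are
the Fock spaces of the active and of the neutral particles.

\begin{prop}\label{p:neutral}
$S$ restricts to a unitary operator $S_0$ of $\cF_0$.
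\end{prop}
\prf
In a sector containing an active type, $Q$ is a non-constant analytic
function, and vanishes only on a null set. Hence $\cF_0\cap\cF_<$ is the
kernel of $Q$ in $\cF_<$, and it reduces $S$. One concludes by boost
invariance.
\finprf

\subsection{Two-body collisions}

\begin{lem}\label{l:kin}
Let $(m_1,m_2)\neq(m_3,m_4)$ be pairs of positive masses, and let
$\vph_1,\dots,\vph_4$ be analytic on $\theta<0$. For a total momentum above
both thresholds, let $\theta_1>\theta_2$ and $\theta_3>\theta_4$ be the
rapidities of the two pairs. If
\begin{equation}\label{four}
\vph_1(\theta_1)+\vph_2(\theta_2)=\vph_3(\theta_3)+\vph_4(\theta_4)
\end{equation}
for all such momenta with $P_+<m_0$, then all the $\vph_j$ belong to $\cE_0$.
\end{lem}
\prf
Put $P_+=e^t$, and let $y$ and $g$ be the fractions of $P_+$ carried by the
particles 2 and 4. Then $\theta_j=t+h_j$, with
\[
h_1=\log\frac{1-y}{m_1},\quad h_2=\log\frac{y}{m_2},\quad
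h_3=\log\frac{1-g}{m_3},\quad h_4=\log\frac{g}{m_4},
\]
and the squared mass is
\begin{equation}\label{mass}
\sigma=\frac{m_1^2}{1-y}+\frac{m_2^2}{y}=\frac{m_3^2}{1-g}+\frac{m_4^2}{g}.
\end{equation}
Near $y=0$ this gives $g=y\rho(y)$, with $\rho$ analytic and
$\rho(0)=m_4^2/m_2^2$. The function $\rho$ is not constant. If it were,
(\ref{mass}) would give $m_1^2(1-\rho y)=m_3^2(1-y)$, hence $\rho=1$ and
$(m_1,m_2)=(m_3,m_4)$. It follows that no difference $h_i-h_j$, $i\neq j$, is
constant.

We first apply Abel's elimination method. Choose $y_0$ where the four numbers
$h_j'(y_0)$ are distinct, and differentiate (\ref{four}) $k$ times in $y$, for
$0\le k\le3$. The functions $\Phi_j(t)=\pm\vph_j(t+h_j(y_0))$ obey
\[
\sum_jp_{kj}(\partial_t)\Phi_j=0,\qquad
p_{kj}(s)=h_j'(y_0)^ks^k+\mbox{lower powers of $s$}.
\]
The polynomial $\det(p_{kj})$ is non-zero, since its coefficient of $s^6$ is a
Vandermonde determinant. By Cramer's rule, the corresponding differential
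operator annihilates each $\Phi_j$. Thus $\vph_j$ is a finite sum of terms
$A_j(\theta)e^{s\theta}$, with $s\in\CC$ and $A_j$ a polynomial. The
dependence on $t$ shows that the terms with a given $s$ obey (\ref{four})
separately, for all real $t$.

Fix $s$ and take $t=0$. The terms 1 and 3 are analytic at $y=0$. So then is
$y^s\,\Lambda(y,\log y)$, where
\[
\Lambda(y,L)=m_2^{-s}A_2(L-\log m_2)-m_4^{-s}\rho^sA_4(L+\log\rho-\log m_4).
\]
By continuation around $y=0$, the polynomial $\Lambda$ vanishes if
$s\notin\ZZ$, and is independent of $L$ if $s\in\ZZ$. Suppose
$(A_2,A_4)\neq(0,0)$, and let $d$ be the larger degree. If $s\neq0$, the
coefficient of $L^d$ is $c-c'\rho^s$ with $(c,c')\neq(0,0)$. It does not
vanish identically, so that $s\in\ZZ$ and $d=0$. If $s=0$ and $d\geq2$, the
vanishing of the coefficients of $L^d$ and $L^{d-1}$ would make $\log\rho$
constant, so that $d\leq1$. The reflection $\theta\to-\theta$ exchanges the
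fast and the slow particles and changes $s$ into $-s$. It gives the same
conclusions for $(A_1,A_3)$.

It remains to exclude the integers $|s|\geq2$. By the same reflection we may
take $s\geq2$, and the identity reads
\[
F(y):=c_1(1-y)^s+c_2y^s=c_3(1-g)^s+c_4g^s=:G(g).
\]
At $y=0$ we get $c_1=c_3$. If $c_1=0$, then $c_2=c_4\rho^s$, and all the $c_j$
vanish. Suppose $c_1\neq0$. Then $F$ and $G$ are non-constant polynomials, and
the terms of order $y$ give $m_2=m_4$, whence $m_1\neq m_3$. By (\ref{mass}),
\[
\sigma y^2-(\sigma+m_2^2-m_1^2)\,y+m_2^2=0,
\]
with discriminant $(\sigma-(m_1+m_2)^2)(\sigma-(m_1-m_2)^2)$, and similarly
for $g$. The two discriminants have simple roots, and their largest roots
differ. Hence $y$ and $g$ generate distinct quadratic extensions of
$\CC(\sigma)$, and $F(y)=G(g)$ lies in $\CC(\sigma)$. Thus $F$ takes the same
value at the two roots $y$, and $G$ at the two roots $g$. One of the pairs has
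unequal masses, say $m_1\neq m_2$. As $\sigma\to0$, one root $y$ tends to
infinity while the other stays bounded. This is impossible for a non-constant
polynomial $F$.
\finprf

\begin{prop}[Elasticity]\label{p:elastic}\hfill\\
If $\alpha$ or $\beta$ is active, $S$ maps the sector $(\alpha,\beta)$ onto
itself, and $R_{\alpha\beta}$ is unitary almost everywhere.
\end{prop}
\prf
By boost invariance it is enough to consider $\psi\in\cF_<$ in this sector.
There $Q=h(P_+,P_-)$, with $h$ analytic above threshold. Hence $S\psi$ is
supported above this threshold, on the set where $Q=h(P_+,P_-)$. The momentum
distribution of $\psi$ is absolutely continuous, so that $S\psi$ has no
component with $n\leq1$ particles. If it has a component in a sector
$(\alpha_1,\dots,\alpha_n)$, then by analyticity
\begin{equation}\label{onshell}
\sum_j\vph_{\alpha_j}(\theta_j)=h(P_+,P_-)
\end{equation}
on an open subset of that sector.

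Let $n\geq3$. The gradient of the left-hand side is a combination of those of
$P_+$ and $P_-$. Thus, for any three particles,
\begin{equation}\label{det}
\det\big(m_{\alpha_j}e^{\theta_j},\ m_{\alpha_j}e^{-\theta_j},\
\vph'_{\alpha_j}(\theta_j)\big)=0 .
\end{equation}
Varying one rapidity at a time, we see that each $\vph'_{\alpha_j}$ is a
combination of $e^{\pm\theta}$, so that all the $\alpha_j$ are neutral. Then
$h$ vanishes on an open set, and $\vph_\alpha$, $\vph_\beta$ are constant,
which is excluded.

Let $n=2$. The momenta above both thresholds with $P_+<m_0$ form a connected
set, on which (\ref{onshell}) therefore holds. By lemma \ref{l:kin}, the
ordered pair of masses is unchanged, and so are the rapidities.
Differentiating (\ref{onshell}) gives $\vph'_{\alpha_1}=\vph'_\alpha$ and
$\vph'_{\alpha_2}=\vph'_\beta$, that is $(\alpha_1,\alpha_2)=(\alpha,\beta)$.
Hence the square matrix $R_{\alpha\beta}$ is isometric, and thus unitary.
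\finprf

\begin{rmk}\rm
The function $\theta$ cannot be removed from $\cE_0$ in lemma \ref{l:kin}. If
$m_1=m_2$ and $m_3=m_4$, one has $\theta_1+\theta_2=\theta_3+\theta_4$.
\end{rmk}

\section{Factorization of the $S$-matrix\label{s:fact}}

We compute $S$ on the vectors $e^{i\tau Q}\psi$, as the integer $\tau$ tends
to infinity. Space and time are measured in units of $\tau$, and $u=t/\tau$
denotes the rescaled time. We say that a family $X_\tau$ is \emph{localized}
in a compact set $C\subset\RR^{1+1}$ if $\|X_\tau\|$ grows at most
polynomially and if, for each neighbourhood $N$ of $C$, $X_\tau$ is within
$O(\tau^{-\infty})$ of the algebra generated by the double cones contained in
$\tau N$.

\begin{lem}\label{l:cluster}
Let $C_1,\dots,C_k$ be mutually spacelike compact sets, and let $X^i_\tau$ and
$Y^i_\tau$ be localized in $C_i$. Then
\[
\langle Y^1_\tau\cdots Y^k_\tau\Omega,\,X^1_\tau\cdots X^k_\tau\Omega\rangle
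=\prod_i\langle Y^i_\tau\Omega,X^i_\tau\Omega\rangle+O(\tau^{-\infty}).
\]
\end{lem}
\prf
Replace the operators by their local approximants. By locality, the left-hand
side becomes the vacuum expectation of $\prod_i(Y^i_\tau)^*X^i_\tau$. Each
factor commutes with the others, also after a time translation of size at most
$c\tau$, for some $c>0$. Now the cluster theorem \cite{Fr} states that, if
$[X(t,0),Y]=0$ for $|t|<r$, then
\[
|\langle\Omega,XY\Omega\rangle-\langle\Omega,X\Omega\rangle
\langle\Omega,Y\Omega\rangle|\leq e^{-m_0r}\|X\|\,\|Y\| .
\]
One applies it $k-1$ times.
\finprf

To a particle $(\theta,\alpha)$ we attach the line
\begin{equation}\label{line}
x_\alpha(u;\theta)=u\tanh\theta-\frac{\vph'_\alpha(\theta)}{m_\alpha\cosh\theta}.
\end{equation}
The neutral lines pass through the origin. A \emph{box} $I$ consists of types
$\alpha_1,\dots,\alpha_n$ and of bounded open intervals $I_1>\dots>I_n$ with
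disjoint closures, such that $P_+<m_0$ on $\prod\bar I_j$. It defines the
subspace $\cF_I=\bigotimes_jL^2(I_j;K_{\alpha_j})$ of $\cF_<$. A time $u$ is
\emph{free} for $I$ if the sets $\Gamma_j(u)=x_{\alpha_j}(u;\bar I_j)$ are
pairwise disjoint. This is the case when $|u|$ is large.

For $\xi_j\in C_c^\infty(I_j;K_{\alpha_j})$, choose $B_j$ by lemma \ref{l:B},
and $\chi_j\in C_c^\infty(I_j)$ equal to 1 on the support of $\xi_j$. With the
notation (\ref{HR}), put
\[
B^j_\tau(u)=B_j\big[\chi_je^{i\tau\vph_{\alpha_j}},\tau u\big],
\qquad\mbox{so that}\quad B^j_\tau(u)\Omega=e^{i\tau\vph_{\alpha_j}}\xi_j .
\]
Let $\widehat\cH$ be the ultrapower of $\cH$ along a free ultrafilter. Its
vectors are the classes $[\Phi_\tau]$ of bounded sequences, and its scalar
product is the limit of the scalar products.

\begin{lem}\label{l:W}
For each free time $u$, there is an isometry $W_u:\cF_I\to\widehat\cH$ such
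that
\[
W_u(\xi_1\otimes\dots\otimes\xi_n)=[B^1_\tau(u)\cdots B^n_\tau(u)\Omega].
\]
It is constant on each interval of free times. For $u$ near $-\infty$ one has
$W_u\psi=[W_\inn e^{i\tau Q}\psi]$, and for $u$ near $+\infty$ one has
$W_u\psi=[W_\out e^{i\tau Q}\psi]$.
\end{lem}
\prf
Put $r=\tau(1+|u|)$. The $p$-integral defining $B^j_\tau(u)$ is bounded. Its
phase has derivative $x-\tau x_{\alpha_j}(u;\theta)$, and its higher
derivatives are $O(r)$. Integrating by parts, we see that for any
$\epsilon>0$ the integral is $O((r+|x|)^{-\infty})$ when $x$ is at distance at
least $\epsilon r$ from $\tau\Gamma_j(u)$. Thus $B^j_\tau(u)$ and
$\partial_uB^j_\tau(u)$ have norms polynomial in $r$. Up to $O(r^{-\infty})$,
they are localized within distance $\epsilon r$ of
$\{\tau u\}\times\tau\Gamma_j(u)$, for any $\epsilon>0$.

At a fixed free time, lemma \ref{l:cluster} shows that the scalar products of
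the vectors $B^1_\tau(u)\cdots B^n_\tau(u)\Omega$ tend to those of the vectors
$\xi_1\otimes\dots\otimes\xi_n$. Hence $W_u$ is well defined, independent of
the choices made, and isometric.

On a closed interval of free times, bounded or not, the $\Gamma_j(u)$ are at
distance at least $c(1+|u|)$ from each other. Since
$\partial_uB^j_\tau(u)\Omega=0$, the derivative of
$B^1_\tau(u)\cdots B^n_\tau(u)\Omega$ is a sum of terms which contain a
commutator $[\partial_uB^j_\tau(u),B^k_\tau(u)]$ with $j\ne k$. It is therefore
$O(r^{-\infty})$, and its integral over the interval is $O(\tau^{-\infty})$.
Finally, the limits $u\to\mp\infty$ at fixed $\tau$ are given by the
Haag--Ruelle theorem.
\finprf

A configuration with $P_+<m_0$ is called \emph{generic} if
\begin{itemize}
\item an active line never passes through the crossing point of two other
lines;
\item at $u=0$, the active lines are at distinct non-zero positions.
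\end{itemize}
These conditions are open, and they hold almost everywhere. Indeed, three
lines are concurrent exactly when (\ref{det}) holds, and this analytic equation
is not an identity if one of the types is active. Similarly,
$x_\alpha(0;\theta)$ is not constant when $\alpha$ is active.

\begin{defi}[Crossing operators]\hfill\\
In a generic configuration, consider the pairs $i<j$ which contain an active
particle. Let $F_-$ (resp.\ $F_+$) be the product of the $R_{ij}$ over those
pairs whose lines cross at a negative (resp.\ positive) time, later crossings
standing on the left.
\end{defi}
Simultaneous crossings involve disjoint pairs, so that their order is
irrelevant. For the same reason, the same ordered product can be used in a
neighbourhood of a generic configuration. By property \ref{p:elastic}, $F_\pm$
are unitary multiplication operators on $\cF_<$.

\begin{theo}\label{t:fact}
Let a massive theory have a higher charge. Then, on $\cF_<$,
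\begin{equation}\label{fact}
S=F_+\,(1\otimes S_0)\,F_- .
\end{equation}
In particular, every active type is transparent.
\end{theo}
\prf
Let $z$ and $z'$ be generic configurations. We show that the two sides of
(\ref{fact}) have the same matrix elements between $\cF_I$ and $\cF_{I'}$, for
small enough boxes $I\ni z$ and $I'\ni z'$. This is sufficient: two compact
sets of generic configurations can be cut into finitely many pieces, such that
each pair of pieces lies in such a pair of boxes.

Let $u_1<\dots<u_l<0$ be the negative crossing times of $z$, and put
\[
C(u,x)=[u-\delta,u+\delta]\times[x-2\delta,x+2\delta].
\]
Choose $\delta$ so small that the intervals $[u_k-\delta,u_k+\delta]$ and
$[-\delta,\delta]$ are disjoint and that, for each $k$, the sets $C(u_k,x)$
centred at the distinct positions of the lines at time $u_k$ are mutually
spacelike. Impose the same at the positive crossing times of $z'$, and at time
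$0$ for the lines of $z$ and $z'$ together. Then take the boxes so small that:
\begin{itemize}
\item two sets $\Gamma_i(u)$, $\Gamma_j(u)$ of the same box meet only when $u$
differs by less than $\delta$ from the crossing time of the central lines;
\item during each of the above time intervals, $\Gamma_j(u)$ stays in the set
$C$ attached to its central line.
\end{itemize}

\emph{One crossing time.} Let the lines $i<j$ cross at time $u_k$. One of them
is active, since neutral lines meet at $u=0$. Apply lemma \ref{l:W} to the box
formed by these two particles alone. With property \ref{p:elastic}, we get
\[
W_{u_k-\delta}\,\psi=[W_\inn e^{i\tau Q}\psi]=[W_\out e^{i\tau Q}R_{ij}\psi]
=W_{u_k+\delta}\,R_{ij}\psi .
\]
For a box with one particle, $W_u$ does not depend on $u$. Now return to $I$,
and group the particles according to their position at time $u_k$. Each group
has one or two elements. The operators $B^j_\tau(u_k\pm\delta)$ can be
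reordered accordingly, up to $O(\tau^{-\infty})$, and those of a group are
localized in its set $C$. By lemma \ref{l:cluster}, for products $\psi,\psi'$
of smooth functions,
\[
\langle W_{u_k+\delta}\psi',W_{u_k-\delta}\psi\rangle
=\langle\psi',R^{(k)}\psi\rangle ,
\]
where $R^{(k)}$ is the product of the $R_{ij}$ over the crossings at time
$u_k$. This extends to $\cF_I$ by continuity. As both maps are isometries and
$R^{(k)}$ is unitary, $W_{u_k-\delta}=W_{u_k+\delta}R^{(k)}$.

All the other times in $(-\infty,-\delta]$ are free. Using lemma \ref{l:W},
and arguing in the same way for $I'$, we obtain
\begin{equation}\label{halves}
[W_\inn e^{i\tau Q}\psi]=W_{-\delta}F_-\psi,\qquad
[W_\out e^{i\tau Q}\psi']=W'_{\delta}F_+^*\psi'
\end{equation}
for $\psi\in\cF_I$ and $\psi'\in\cF_{I'}$, where $W'_u$ refers to $I'$.

\emph{The time $u=0$.} We claim that
\begin{equation}\label{middle}
\langle W'_\delta\psi',W_{-\delta}\psi\rangle
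=\langle\psi',(1\otimes S_0)\psi\rangle .
\end{equation}
It is enough to take products of smooth functions. Group the particles of $z$
and $z'$ according to their position at time $0$, and use lemma
\ref{l:cluster}. The group at the origin consists of all the neutral
particles. Lemma \ref{l:W}, applied to them alone, shows that it contributes
\[
\langle W_\out\psi'_0,W_\inn\psi_0\rangle=\langle\psi'_0,S_0\psi_0\rangle ,
\]
where $\psi_0$, $\psi'_0$ are the neutral factors. Any other group contains at
most one active particle of $z$ and one of $z'$. It contributes $0$ if it has
a single element, and $\langle\xi',\xi\rangle$ otherwise. If $z$ and $z'$ have
the same active particles, the product of these factors is the scalar product
in $\cF_{\rm act}$. If not, both vanish once the boxes are small. This proves
(\ref{middle}).

Since $Q$ is conserved,
$\langle\psi',S\psi\rangle=\langle W_\out e^{i\tau Q}\psi',
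W_\inn e^{i\tau Q}\psi\rangle$ for every $\tau$. Together with (\ref{halves})
and (\ref{middle}), this gives (\ref{fact}). For $\alpha$ active, the three
factors in (\ref{fact}) commute with $Q[f\pi_\alpha]$. Transparency follows by
boost invariance.
\finprf

\begin{coro}[Factorization from one charge]\label{c:fact}\hfill\\
Suppose that all the types are active. This is the case if a charge
$e^{s\theta}q_0$ is conserved, with $s\neq0,\pm1$ and $q_0$ invertible. Then
$S$ preserves the number, the masses and the momenta of the particles, and
acts on $n$ particles by
\begin{equation}\label{product}
S=(R_{n-1,n})\,(R_{n-2,n}R_{n-2,n-1})\cdots(R_{1n}\cdots R_{13}R_{12}).
\end{equation}
Almost everywhere, the $R_{ij}$ are unitary and obey
\begin{equation}\label{YBE}
R_{12}R_{13}R_{23}=R_{23}R_{13}R_{12}.
\end{equation}
\end{coro}
\prf
Here $S=F_+F_-$ on $\cF_<$. Three generic lines cross in the order $12,13,23$
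or in the opposite one. The function $-q$ is also a higher charge. Its lines
are the images of (\ref{line}) under $(u,x)\mapsto(-u,-x)$, which reverses the
order. Comparing the two expressions for $S$ gives (\ref{YBE}).

The crossings of $n$ generic lines form a reduced word for the longest
permutation. Any two such words are related by braid moves and commutations,
so that $F_+F_-$ equals (\ref{product}). Boost invariance removes the
restriction to $\cF_<$.
\finprf

We say that $S$ \emph{factorizes} when the conclusions of the corollary hold.

\begin{rmk}\rm
If $S$ preserves the set of rapidities, the function $e^{2\theta}$ is
conserved. The corollary thus contains a proof, from definition
\ref{d:theory}, that purely elastic scattering is always factorized.
\end{rmk}

\section{Application to non-local charges\label{s:nonlocal}}

Non-local charges are not additive. We extract additive ones from them by a
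fibrewise form of Dixmier's averaging. Fix a decomposition of $K$, and
restrict $(P_+,P_-)$ to a compact set. A pair $(X_\inn,X_\out)$ of bounded
operators of multiplication by matrices in $\mathrm{End}\,V(z)$ is called
\emph{intertwined} if $SX_\inn=X_\out S$. Since $S$ is unitary, these pairs
form a $*$-algebra.

\begin{lem}\label{l:average}
Let $(A^k_\inn,A^k_\out)$, $k\geq1$, and $(X_\inn,X_\out)$ be intertwined
pairs, and let $h$ be a scalar function of the configuration. Suppose that,
for $\sharp=\inn,\out$ and almost every $z$,
\[
\Tr\big(\Pi X_\sharp(z)\big)=h(z)\Tr\Pi
\]
for every matrix $\Pi$ commuting with all the $A^k_\sharp(z)$ and their
adjoints. Then $S$ commutes with $h$. The same holds for $S_0$ on $\cF_0$.
\end{lem}
\prf
We may take the $A^k_\sharp$ Hermitian and of norm at most 1. The unitaries
$U_k=\exp(iA^k_\sharp(z))$ then have the same commutant. The map
\[
\Phi(X)=\sum_{k\geq1}2^{-k}\,U_kXU_k^*
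\]
preserves intertwined pairs, and is a contraction for the operator norm and
for the Hilbert--Schmidt norm of each fibre. By strict convexity of the
latter, its fixed points form the commutant of the $U_k$. By the mean ergodic
theorem, $N^{-1}\sum_{l<N}\Phi^l(X_\sharp)$ converges in each fibre to the
orthogonal projection of $X_\sharp(z)$ on this commutant, which is $h(z)$. The
convergence is bounded, hence strong, so that $(h,h)$ is intertwined.
\finprf

\begin{defi}[L\"uscher charge]\label{d:Lu}\hfill\\
Let a compact simple Lie algebra $\mathfrak g$ act on $K$ by Hermitian
matrices $t^a$ commuting with the mass, with $[t^a,t^b]=if^{abc}t^c$ in an
orthonormal basis. For a real constant $\kappa$, put
\[
T^a=\sum_jt^a_j,\qquad
J^a_{\inn/\out}=\sum_j\theta_jt^a_j\pm\kappa\sum_{i<j}f^{abc}\,t^b_it^c_j .
\]
The theory has a L\"uscher charge if the action is non-trivial, and if
$ST^a=T^aS$ and $SJ^a_\inn=J^a_\out S$ on the states of bounded energy.
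\end{defi}
This is the action on scattering states found in \cite{Lu}. We do not assume
that these operators obey the Yangian relations.

\begin{theo}\label{t:nonlocal}
A massive theory with a L\"uscher charge has a higher charge, whose neutral
particles are the singlets of $\mathfrak g$. Hence all the other particles are
transparent, and $S$ factorizes if there are no singlets.
\end{theo}
\prf
Decompose $K$ into irreducible modules $K_\alpha$ of definite mass. We first
show that $T^a$ and $J^a_\sharp$ generate $\mathrm{End}\,V(z)$ for almost every
$z$. Let $\kappa=0$. Since $[\mathfrak g,\mathfrak g]=\mathfrak g$, commutators
produce $\sum_j\theta_j^kt^a_j$ for all $k\geq0$. The rapidities being
distinct, we get each $t^a_j$, and thus all of $\mathrm{End}\,V(z)$.

Choose words in the generators which form a basis at one such point. For
general $\kappa$, the determinant of their coordinates is a homogeneous
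polynomial in $(\theta_1,\dots,\theta_n,\kappa)$, and it is not identically
zero on $\kappa=0$. For each fixed $\kappa$, it is therefore a non-zero
polynomial in the rapidities, as required.

The commutants in lemma \ref{l:average} are thus trivial, and we only have to
compute normalized traces, denoted $\tr$. On $K_\alpha$ one has $\tr t^a=0$
and $\tr(t^at^b)=\gamma_\alpha\delta^{ab}$, where $\gamma_\alpha>0$ except for
singlets. Put $D=\dim\mathfrak g$ and $\lambda=\kappa^2\sum(f^{abc})^2$. A
monomial has zero trace if some particle carries exactly one generator. Hence,
for both $\sharp=\inn,\out$,
\[
\tr\sum_a(T^a)^2=D\sum_j\gamma_{\alpha_j},\qquad
\tr\sum_a(J^a_\sharp)^2=D\sum_j\gamma_{\alpha_j}\theta_j^2
+\lambda\sum_{i<j}\gamma_{\alpha_i}\gamma_{\alpha_j}.
\]
By the lemma, $S$ commutes with these two functions. Subtracting
$\frac\lambda2(\sum_j\gamma_{\alpha_j})^2$ from the second one, we find that
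$\sum_\alpha\vph_\alpha\pi_\alpha$ is conserved, with
\[
\vph_\alpha(\theta)=D\gamma_\alpha\theta^2-\frac\lambda2\,\gamma_\alpha^2 .
\]
After merging the types with the same $(m_\alpha,\gamma_\alpha)$, this is a
higher charge. One concludes with theorem \ref{t:fact} and corollary
\ref{c:fact}.
\finprf

\section{Monodromy matrices and neutral particles\label{s:mono}}

Theorem \ref{t:fact} leaves $S_0$ undetermined. We now constrain it, under two
further hypotheses. The letters $a,b$ label the mass levels $K_a$.
\begin{itemize}
\item[(A)] A compact group $G$ of unitaries of $K$, whose action on $\cF$
commutes with $S$, preserves each mass level and acts irreducibly on it. It
may be finite or trivial.
\item[(B)] If $R_{ab}(\theta)$ is unitary for almost all $\theta>0$, then it
is real analytic for $\theta>0$.
\end{itemize}
Condition (A) excludes accidental degeneracies, and (B) corresponds to the
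elastic analyticity assumed in \cite{CM}. The following notion replaces the
assumption, also made there, that scattering occurs.

\begin{defi}[Connected theory]\label{d:conn}\hfill\\
Let $\cE$ be the space of functions
$p_0(\theta)+p_+(\theta)e^\theta+p_-(\theta)e^{-\theta}$, with $p_0,p_\pm$ real
polynomials. The level $a$ is decoupled from $b$ if $R_{ab}$ is unitary and
$\det R_{ab}=e^{i\delta_{ab}}$, with $\delta_{ab}\in\cE$. The theory is
connected if the levels cannot be split into two non-empty classes, with every
level of the first decoupled from every level of the second.
\end{defi}

Let $\cT$ be the set of transparent mass levels, and suppose it is not empty.
The function equal to $e^{2\theta}$ on these levels and to $0$ on the others is
a higher charge, whose types are the mass levels. From now on, $\cF_0$ and
$S_0$ refer to this charge. For $a\in\cT$, property \ref{p:elastic} and (B)
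show that $R_{ab}$ is unitary and analytic. Thus
$\det R_{ab}=e^{i\delta_{ab}}$, with $\delta_{ab}$ real analytic on
$\theta>0$.

For $t>0$ and a neutral configuration $z=(\theta_j,b_j)$ with $P_+<m_0$, put
$R_j=R_{ab_j}(t-\theta_j)$, acting on $K_a\otimes V(z)$, and
\begin{equation}\label{mono}
T_\inn(t)=R_n\cdots R_1,\qquad T_\out(t)=R_1\cdots R_n .
\end{equation}
In factorized theories, such ordered products give the action on asymptotic
states of the monodromy matrix \cite{DEM} and of the vertex operators of
\cite{Ra}, and generate integrals of motion. Here they are conserved although
$S_0$ is not known to be elastic.

\begin{prop}\label{p:mono}
On $K_a\otimes(\cF_0\cap\cF_<)$, one has for all $t>0$
\[
(1\otimes S_0)\,T_\inn(t)=T_\out(t)\,(1\otimes S_0).
\]
\end{prop}
\prf
Consider the states with one particle of level $a$ and rapidity $t$, together
with neutral particles whose total $P_+$ is smaller than $m_0e^t$. The active
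particle is faster than all the neutral ones, before and after the action of
$S_0$. Take first such states in $\cF_<$.

For the charge $e^{2\theta}$, the active line passes to the left of the origin.
It crosses no neutral line at negative times, and all of them at positive
times, the slowest first. Theorem \ref{t:fact} gives
$S=T_\out(t)(1\otimes S_0)$. For the charge $-e^{2\theta}$, it passes to the
right of the origin, after crossing all the neutral lines, the fastest first.
This gives $S=(1\otimes S_0)T_\inn(t)$.

By boost invariance, the two expressions agree without the restriction to
$\cF_<$. Both are multiplication operators in $t$. They thus agree for almost
all $t>0$ on the space of the statement, and for all $t>0$ by continuity.
\finprf

The time delay matrix $-iT^*\partial_tT$ is not a sum of one-particle terms.
However, it becomes one when tested against the commutant of $T$.

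\begin{lem}\label{l:trace}
Let $T$ be one of the matrices (\ref{mono}), at a given $t$. If
$\Pi\in\mathrm{End}\,V(z)$ and $1\otimes\Pi$ commutes with $T$, then
\[
\Tr\big((1\otimes\Pi)(-iT^*\partial_tT)\big)
=\Tr\Pi\ \sum_j\frac{\delta'_{ab_j}(t-\theta_j)}{\dim K_{b_j}} .
\]
\end{lem}
\prf
Up to a relabelling, $T=R_n\cdots R_1$. Put $U_j=R_{j-1}\cdots R_1$,
$Z_j=R_n\cdots R_j$ and $d_j=-iR_j^*\partial_tR_j$. Then
$-iT^*\partial_tT=\sum_jU_j^*d_jU_j$, and the left-hand side equals
$\sum_j\Tr(\Pi_jd_j)$, where
\[
\Pi_j=U_j(1\otimes\Pi)U_j^*=Z_j^*(1\otimes\Pi)Z_j .
\]
The second equality holds because $T=Z_jU_j$ commutes with $1\otimes\Pi$.

Let $\rho$ and $Y$ be the partial traces of $\Pi$ and of $\Pi_j$ over the
particles $1,\dots,j-1$. The second expression gives
$Y=Z_j^*(1\otimes\rho)Z_j$, so that $Y$ and $1\otimes\rho$ have the same
Hilbert--Schmidt norm. Since $U_j$ acts only on $K_a$ and on these particles,
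the first expression gives $\Tr_{K_a}Y=(\dim K_a)\,\rho$. This means that
$1\otimes\rho$ is the orthogonal projection of $Y$ on the matrices which act
trivially on $K_a$. The norms being equal, $Y=1\otimes\rho$. Therefore
\[
\Tr(\Pi_jd_j)=\Tr(Yd_j)=\Tr\big(\rho\,\Tr_{K_a}d_j\big).
\]
The matrix $\Tr_{K_a}d_j$ commutes with $G$, so that it is a scalar on
$K_{b_j}$ by (A). Its trace is $\delta'_{ab_j}(t-\theta_j)$, and
$\Tr\rho=\Tr\Pi$.
\finprf

\begin{theo}\label{t:main}
Let a massive theory obey (A) and (B). Suppose that it has a higher charge,
for instance a non-zero conserved charge of real spin $s\neq0,\pm1$, or that it
has a L\"uscher charge. Then the set $\cT$ of transparent mass levels is not
empty, and every $a\in\cT$ is decoupled from every $b\notin\cT$.

In particular, if the theory is connected, $S$ factorizes.
\end{theo}
\prf
By theorems \ref{t:fact} and \ref{t:nonlocal}, a non-zero subspace of some
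level $K_a$ is transparent. Let $\pi$ be its projection. The functions
$f\,g\pi g^{-1}$ are conserved for all $g\in G$, and so is their average. By
(A), the average of $g\pi g^{-1}$ is a positive multiple of the projection on
$K_a$. Hence $\cT$ is not empty.

Fix $a\in\cT$, and restrict the momentum in $\cF_0$ to a compact subset of
$\{P_+<m_0\}$. By property \ref{p:mono}, the matrix elements in $K_a$ of
$T_\inn(t)$ and $T_\out(t)$ form intertwined pairs. So do those of the
$t$-derivatives, which exist in norm. Apply lemma \ref{l:average} at $t=1$,
taking for $A^k_\sharp$ the matrix elements of $T_\sharp$, and
$X_\sharp=\Tr_{K_a}(-iT_\sharp^*\partial_tT_\sharp)$. Its hypothesis is lemma
\ref{l:trace}. We find that $S_0$ commutes with $Q[q]$, where
\[
q(\theta)=\sum_{b\notin\cT}\psi_b(\theta)\,\pi_b,\qquad
\psi_b(\theta)=\frac{\delta'_{ab}(1-\theta)}{\dim K_b},\qquad\theta<0 .
\]
The operators $F_\pm$ preserve each fibre, and commute with $Q[q]$ as well. By
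(\ref{fact}), $q$ is conserved.

The space $\cE$ is the union of the kernels of the operators
$(\partial^3-\partial)^N$. Choose $N$ such that this operator annihilates
those $\psi_b$ which belong to $\cE$. It sends the others outside $\cE$, hence
outside $\cE_0$. If there were some $\psi_b\notin\cE$, the conserved function
$(\partial^3-\partial)^Nq$ would be a higher charge for which $b$ is active.
The level $b$ would be transparent by theorem \ref{t:fact}, whereas
$b\notin\cT$. Thus all the $\psi_b$ belong to $\cE$. By integration and
analyticity, $\delta_{ab}\in\cE$.

If the theory is connected, $\cT$ therefore contains all the levels. The
function $e^{2\theta}$ is conserved, and corollary \ref{c:fact} applies.
\finprf

\section{Examples\label{s:ex}}

The statements below concern any massive theory with the indicated particles
and charges. We do not construct these theories.

\subsection{One scalar particle}
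Take $K=\CC$ and a conserved charge $e^{3\theta}$, as expected in the
sinh-Gordon model. By corollary \ref{c:fact}, $S$ is the multiplication by
$\prod_{i<j}R(\theta_i-\theta_j)$, where $R$ is a phase. Neither a charge of
spin $-3$ nor a parity symmetry is needed.

\subsection{The $O(N)$ sigma model}
Take for $K$ the vector representation of $so(N)$, $N\geq3$, with the
non-local charges of \cite{Lu}. For $N=4$, use one of the two simple factors.
Theorem \ref{t:nonlocal} gives (\ref{product}) for every $n$, without using
any local charge. As a consequence, all the operators $\sum_je^{s\theta_j}$
commute with $S$.

\subsection{Charges which vanish on some particles}
Such charges occur in known scattering theories. In the $d_n$ affine Toda
theory, the values of the charges are eigenvectors of the Cartan matrix
\cite{KM}, and one charge of spin $n-1$ is carried by the two spinor particles
alone.

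The hypothesis of connectedness can be checked on the two-body amplitudes.
For $\delta\in\cE$, the function $e^{i\delta}$ is entire and has no zeros.
Hence $a$ is not decoupled from $b$ as soon as the continuation of
$\det R_{ab}$ has one zero or one pole. For instance, take two scalar
particles of masses $m_a\neq m_b$, with
\[
R_{ab}(\theta)=R_{ba}(\theta)
=\frac{\sinh\theta-i\sin\eta}{\sinh\theta+i\sin\eta},\qquad0<\eta<\pi .
\]
Under (B), a higher spin charge carried by $a$ alone forbids all production in
the collisions of the particles $b$ among themselves.

Some hypothesis of this kind is necessary. The tensor product of a free field
with an arbitrary theory has charges of higher spin, and the two factors have
constant mutual phase shifts. The space $\cE$ also contains the phases
proportional to $m_am_b\sinh\theta$. These appear in the gravitational dressing
of \cite{DGM}, which applies to $S$-matrices with particle production.

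\section{Conclusion and perspectives\label{s:concl}}

In a massive theory, a particle which carries a higher charge is transparent.
Its time delays are then additive conserved charges for the particles it goes
through, which become transparent in turn unless they are decoupled from it.
Under (A) and (B), one local or L\"uscher charge on one particle thus implies
the factorization of a connected theory. When the charge is carried by all the
particles, definition \ref{d:theory} is the only other hypothesis.

\medskip

Several questions are left open. We have assumed that $S$ is unitary, that the
mass shells are isolated, and that the particles are bosons created by local
operators. Solitons and charges with fractional statistics would require
another form of lemma \ref{l:cluster}. Decoupling, as we have defined it,
involves only the determinant of $R_{ab}$. We do not know whether, between the
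two classes of theorem \ref{t:main}, the whole matrix must be constant up to a
gravitational phase. Finally, the charges that we obtain act on scattering
states, and it remains to decide which of them come from local currents.

\end{document}
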